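\documentclass[12pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newcommand{\bZ}{\mathbb{Z}}\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}\newcommand{\bN}{\mathbb{N}}
\newcommand{\bE}{\mathbb{E}}\newcommand{\bP}{\mathbb{P}}
\newcommand{\bG}{\mathbf{G}}\newcommand{\bU}{\mathbf{U}}\newcommand{\bS}{\mathbf{S}}
\newcommand{\cA}{\mathcal{A}}\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}\newcommand{\cU}{\mathcal{U}}
\newcommand{\cR}{\mathcal{R}}\newcommand{\cS}{\mathcal{S}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fg}{\mathfrak{g}}\newcommand{\fu}{\mathfrak{u}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sym}{Sym}\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\rk}{rk}\DeclareMathOperator{\tr}{tr}
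\DeclareMathOperator*{\Lim}{Lim}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{proposition*}{Proposition}
\newtheorem*{lemma*}{Lemma}
\theoremstyle{definition}
\newtheorem*{definition*}{Definition}
\newtheorem*{remark*}{Remark}
\newtheorem*{question*}{Question}
\newtheorem{no}[subsubsection]{\S}

\begin{document}

\title[A converse to Poincar\'e recurrence]{A converse to Poincar\'e recurrence for lattices of higher $\bQ$-rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a non-singular action of a lattice of $\bQ$-rank at least two admits an equivalent invariant probability measure as soon as every unipotent element acts conservatively. For $\SL_n(\bZ)$, $n\ge3$, it is enough that one elementary matrix acts conservatively. Thus the only elementwise conservative actions of these groups are those provided by the Poincar\'e recurrence theorem, which answers a question of Glasner, Hartnick and Lederle. The proof rests on a rigidity theorem for $\bZ^d$-actions normalized by unipotent matrices, which we obtain from the Fisher information of Gaussian averages along orbits.
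\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Recurrence and finite invariant measures}

A non-singular transformation is \emph{conservative} if it has no wandering set of positive measure. Poincar\'e's recurrence theorem says that this holds whenever the transformation preserves a probability measure. The converse is false, and infinite ergodic theory is largely the study of its failure: ergodic transformations of Krieger type $\mathrm{II}_\infty$ or $\mathrm{III}$ are conservative, but preserve no probability measure in their measure class.

For a countable group one can ask for recurrence in every direction. Following Glasner and Lederle \cite{GL}, a non-singular action is \emph{elementwise conservative} (e.c.) if each group element acts by a conservative transformation. Probability measure preserving (p.m.p.) actions have this property. Glasner, Hartnick and Lederle \cite{GHL} showed that free groups have many other e.c.\ actions, even on their own space of subgroups.

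In higher rank one expects rigidity, and part of this expectation was confirmed in \cite{GL}: an ergodic e.c.\ action of a center-free lattice of higher $\bQ$-rank is either finite or essentially free. This extends the Nevo--Stuck--Zimmer theorem \cite{SZ} for these groups. It is a result about stabilizers, and it puts no restriction on free actions. Whether such a lattice has any e.c.\ action without an equivalent invariant probability measure was left open in \cite[Subsection 1.5]{GHL}. The purpose of this article is to show that it does not.

\subsection{E.c.\ actions of lattices of higher $\bQ$-rank}

\begin{definition*}
Let $\Lambda$ be a lattice in a connected semisimple Lie group $G$ with finite center. We say that $\Lambda$ has \emph{higher $\bQ$-rank} if $\Ad(G)=\bG(\bR)^\circ$ for an adjoint $\bQ$-simple group $\bG$ with $\rk_\bQ\bG\ge2$ such that $\Ad(\Lambda)$ is commensurable with $\bG(\bZ)$. An element $u\in\Lambda$ is \emph{unipotent} if $\Ad(u)$ is.
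\end{definition*}

\begin{theorem}[Converse to Poincar\'e recurrence]\label{Main}
Let $\Lambda$ be a lattice of higher $\bQ$-rank. For a non-singular action of $\Lambda$ on a standard probability space $(X,\mu)$ the following are equivalent:
\begin{enumerate}[(i)]
\item $\Lambda$ preserves a probability measure equivalent to $\mu$.
\item The action is elementwise conservative.
\item Every unipotent element of $\Lambda$ acts conservatively.
\end{enumerate}
\end{theorem}

No ergodicity, stationarity or integrability is assumed. For the special linear group a single transformation decides the matter. We write $e_{ij}$ for the elementary matrix with entry $1$ in position $(i,j)$.

\begin{theorem}\label{SLn}
Let $n\ge3$. A non-singular action of $\SL_n(\bZ)$ admits an equivalent invariant probability measure if and only if $e_{12}$ acts conservatively.
\end{theorem}

In particular, in every ergodic action of $\SL_n(\bZ)$ of type $\mathrm{II}_\infty$ or $\mathrm{III}$, each elementary matrix has a wandering set of positive measure. Theorem \ref{Main} also shows that the e.c.\ random subgroups of $\Lambda$ studied in \cite{GHL} are exactly the measures equivalent to invariant random subgroups.

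\subsection{Abelian actions with unipotent symmetries}

The main step is a statement about actions of free abelian groups. Let $\Sym^k(\bZ^2)\cong\bZ^{k+1}$ denote the $\SL_2(\bZ)$-module of symmetric tensors in $(\bZ^2)^{\otimes k}$.

\begin{theorem}[Rigidity of symmetric abelian actions]\label{Core}
Let $k\ge1$ and let $V=\Sym^k(\bZ^2)$ act non-singularly and conservatively on $(X,\mu)$. Suppose that for every unipotent $u\in\SL_2(\bZ)$ there is a non-singular automorphism $T_u$ of $X$ such that
\begin{enumerate}[(a)]
\item $T_u\circ v\circ T_u^{-1}=u(v)$ for all $v\in V$;
\item $T_u$ has no $V$-invariant wandering set of positive measure.
\end{enumerate}
Then $V$ preserves a probability measure equivalent to $\mu$.
\end{theorem}

Condition (b) is automatic when $V$ is ergodic. Thus a conservative ergodic $\bZ^2$-action which is isomorphic to all its reparametrizations by $\SL_2(\bZ)$ has an equivalent invariant probability measure. The translation action of $V$ on itself shows that conservativity is needed. The action $v(p,t)=(p,t+\langle v,p\rangle)$ of $\bZ^2$ on $\bR^2\times\bR$ shows that (b) is needed.

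To prove Theorem \ref{Core} we pass to an action of $W=V\otimes\bR$, and we look at the distribution of mass along its orbits from far away. There are three ingredients.

The first is the \emph{Fisher information} of the measure after it has been averaged along orbits by a Gaussian of covariance $r^2A$. Rescaling and averaging over $r\to\infty$ gives a quadratic form $\cJ(A)$. This form depends only on the measure class, and it decreases with $A$. Recurrence under $T_u$ turns this monotonicity into an equality. The equality forces the smoothed density along an orbit to be asymptotically the exponential of a quadratic polynomial.

The second ingredient shows that $\cJ=0$. Otherwise the density is Gaussian with positive probability, so that the mass of an orbit lies in isolated clusters. The directions between points of one cluster then define an equivariant family of measures on the projective space of $W$. Recurrence under the $T_u$ excludes such a family.

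The third ingredient is Fourier analysis. If $\cJ=0$, then Gaussian averages of different shapes are asymptotically equal. In the absence of a finite invariant measure, their spectral measures give an equivariant family of measures on the dual projective space, and this is excluded in the same way.

Theorem \ref{SLn} follows from Theorem \ref{Core} and bounded generation. For Theorem \ref{Main} we use instead that the \emph{conjugates} of a unipotent element are products of boundedly many root elements. We then conclude by the Nevo--Zimmer theorem and Property (T).

\subsection{Variants and refinements}

The equivalence of (i) and (ii) extends to all the groups treated in the main theorem of \cite{GL}.

\begin{theorem}\label{Sarith}
Let $\bG$ be a connected absolutely almost simple group over a number field $K$ with $\rk_K\bG\ge2$. Let $S$ be a finite set of places containing the infinite ones, and let $\Lambda<\bG(K)$ be commensurable with $\bG(\cO_S)$. Then every e.c.\ action of $\Lambda$ admits an equivalent invariant probability measure.
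\end{theorem}

For the action on $\Lambda/\Delta$, Theorem \ref{Main} says that a subgroup $\Delta$ which contains a power of every unipotent element has finite index. This is classical; see \cite{Tits} for Chevalley groups. We obtain the same statement for equivalence relations.

\begin{corollary}\label{Subrel}
Let $\cR$ be the orbit relation of a p.m.p.\ action on $(X,\mu)$ of a lattice $\Lambda$ of higher $\bQ$-rank, and let $\cS\subset\cR$ be a Borel subrelation. Suppose that for every unipotent $u\in\Lambda$ and almost every $x$ there is $n\ge1$ with $(x,u^nx)\in\cS$. Then, up to a nullset, $X$ is a countable union of $\cS$-invariant sets on each of which $\cS$ has finite index in $\cR$.
\end{corollary}

The conclusion of Theorem \ref{Main} is a strengthening of Property (T), as the following observation shows.

\begin{proposition}\label{NonT}
Every countable group without Property (T) has an essentially free ergodic e.c.\ action with no equivalent invariant probability measure.
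\end{proposition}

It is a strict strengthening. A non-elementary hyperbolic group has an infinite torsion quotient \cite{Ol}, and the translation action on this quotient is e.c.

\subsection{Related results and open problems}

\begin{no}
Several of our tools have precedents. That recurrence forces a product structure on conditional measures is the starting point of the high entropy method of Einsiedler and Katok \cite{EK}. Proposition \ref{Recurrence} plays this role here, without an invariant measure. Averaging over scales is familiar from the scenery flow \cite{Ho2}, and Lemma \ref{Ratio} is a weak form of a ratio ergodic theorem, compare \cite{Ho1}. The monotonicity of Fisher information goes back to Stam and Blachman \cite{Bl}. The Fourier argument is a fibered version of the standard proof of relative Property (T) for $\SL_2(\bZ)\ltimes\bZ^2$ \cite{Bu}. Combining such a relative result with bounded generation is due to Shalom \cite{Sh}. Uniform length bounds from a generic element appear in work of Stepanov \cite{St}.
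\end{no}

\begin{no}
Our method needs a copy of $\SL_2(\bZ)$ which normalizes a unipotent subgroup, so it does not reach lattices of $\bQ$-rank at most one.
\begin{question*}
Does every e.c.\ action of an irreducible lattice of higher \emph{real} rank admit an equivalent invariant probability measure?
\end{question*}
The group $\SL_2(\bZ[\sqrt2])$ is a natural test case. For a uniform lattice, a positive answer would imply that a subgroup which contains a power of every element has finite index.
\end{no}

\subsection{Organization of the article}
Section \ref{SecPrelim} contains preliminaries. In Section \ref{SecCluster} we reduce Theorem \ref{Core} to a statement about $\bR^d$-actions and rule out clusters. Section \ref{SecFisher} treats the Fisher information and completes the proof of Theorem \ref{Core}. Section \ref{SecLattice} passes from abelian subgroups to lattices. The theorems from the introduction are collected in Section \ref{SecCollect}. A lemma or proposition inside a numbered paragraph is cited by the number of that paragraph.

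\section{Preliminaries}\label{SecPrelim}

\subsection{Conservativity}

\begin{no}\label{Cons}
All measure spaces are standard and $\sigma$-finite, and all actions are non-singular. On a probability space $(X,\mu)$ we write $\omega_T=d(\mu\circ T)/d\mu$. The Koopman representation $\kappa$ of a group action satisfies $\langle\kappa(\gamma)1,1\rangle=\int\sqrt{\omega_\gamma}\,d\mu$.

We use the following standard facts \cite[Chapter 1]{Aa}. A transformation $T$ is conservative if and only if $\sum_{n\ge1}\omega_{T^n}=\infty$ almost everywhere. Conservativity passes to non-zero powers, conjugates and factors. We say that $T$ is \emph{conservative on} an invariant $\sigma$-algebra $\cA$ if $\cA$ contains no wandering set of positive measure. In this case Halmos' recurrence theorem applies to every $\cA$-measurable map $F$ into a separable metric space: for almost every $x$, both sequences $(F(T^nx))_{n\ge1}$ and $(F(T^{-n}x))_{n\ge1}$ have a subsequence converging to $F(x)$.

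An action of $V\cong\bZ^d$ is \emph{conservative} if $\sum_vh(vx)\omega_v(x)=\infty$ almost everywhere for one, equivalently every, positive integrable $h$. This holds if some non-zero element of $V$ acts conservatively.

For an action of a countable group $\Lambda$ there is a largest invariant set, modulo nullsets, on which $\mu$ is equivalent to a finite invariant measure. We call it the \emph{finite part}. It is preserved by the normalizer of $\Lambda$. It is null if and only if $\kappa$ has no non-zero invariant vector.
\end{no}

\subsection{Tame sets}

\begin{no}\label{Tame}
Let a countable group $\Lambda$ act on $(X,\mu)$. We call $C\subset\Lambda$ \emph{tame} if for every $\eps>0$ there is $\delta>0$ such that $\mu(E)<\delta$ implies $\mu(s^{-1}E)<\eps$ for all $s\in C$. Equivalently, for every $\eps>0$ there is $M_\eps$ with
\begin{equation}\label{TameLinear}
\int h\circ s\,d\mu\le M_\eps\int h\,d\mu+\eps\qquad(s\in C,\ 0\le h\le1).
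\end{equation}
This depends only on the class of the probability measure $\mu$, and it passes to invariant subsets of $X$. Finite sets are tame. So are subsets, finite unions and products $CC'$ of tame sets.

\begin{lemma*}
A subgroup is tame if and only if it preserves a probability measure equivalent to $\mu$.
\end{lemma*}
\begin{proof}
An invariant measure clearly gives tameness. Conversely, let $H$ be tame and choose $\delta$ for $\eps=1/2$. For $s\in H$ put $q=ds_*\mu/d\mu$. The set $\{q>2/\delta\}$ has $\mu$-measure less than $\delta$, hence $s_*\mu$-measure less than $1/2$. Therefore $\int\sqrt q\,d\mu\ge\frac12\sqrt{\delta/2}$. So the closed convex hull of $\kappa(H)1$ does not contain $0$, and its element of least norm is a non-zero invariant vector. Applying this to the complement of the finite part shows that this complement is null.
\end{proof}
\end{no}

\subsection{Averaging over scales}

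\begin{no}
Fix a non-principal ultrafilter on $\bN$. For a bounded measurable family $(F_r)_{r\ge1}$ in a space $L^\infty(Y)$, let $\Lim_rF_r$ be the weak-$*$ limit along this ultrafilter of
\[
\frac1N\int_0^NF_{e^t}\,dt .
\]
This operation is linear and positive, and it commutes with non-singular automorphisms of $Y$. It vanishes on families which tend to $0$ in measure. It satisfies $\Lim_rF_{cr}=\Lim_rF_r$ for all $c>0$. We use the same symbol for bounded families of numbers.
\end{no}

\section{Actions of $\bR^d$ with unipotent symmetries}\label{SecCluster}

\subsection{Reduction to a continuous statement}

\begin{no}\label{LinAlg}
Let $W=\Sym^k(\bR^2)$, with the inner product inherited from $(\bR^2)^{\otimes k}$, and let $d=k+1\ge2$. Let $\cU\subset\GL(W)$ be the image of the set of non-trivial unipotent elements of $\SL_2(\bZ)$. It is closed under inverses and transposes.

Each $u\in\cU$ is a single Jordan block. Its fixed line is spanned by $e_u=p^{\otimes k}$, where $p$ is a unit vector fixed by the corresponding $2\times2$ matrix. Every point of the projective space $\bP(W)$ converges to $[e_u]$ under $u^n$, and
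\begin{equation}\label{RankOne}
u^n/\|u^n\|\longrightarrow\pm\,e_u\,e_{u^\top}^\top\qquad(n\to\infty).
\end{equation}
The last formula is evident for $k=1$ and follows in general by taking tensor powers. Every rational direction $p$ occurs. The directions $(1,j)$, $0\le j\le k$, give a basis of $W$ consisting of pairwise non-orthogonal vectors $e_u$. A symmetric operator which has these $d$ vectors as eigenvectors is therefore scalar.
\end{no}

\begin{no}\label{Continuous}
Let $W$ act on a non-zero measure space $(Y,m)$ by a measure preserving Borel action, written $y\mapsto y+w$. An \emph{automorphism of type} $g\in\GL(W)$ is a non-singular Borel automorphism $T$ of $Y$ with $T(y+w)=Ty+gw$. Let $\cI$ be the $\sigma$-algebra of $W$-invariant sets. Let $\cA\subset\cI$ be the $\sigma$-algebra of sets which are invariant under all automorphisms of type $1$. In both cases invariance is understood modulo nullsets. Automorphisms of any type preserve $\cI$ and $\cA$.

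\begin{theorem*}
The following three conditions cannot hold simultaneously.
\begin{enumerate}[\rm(H1)]
\item $\int_Wh(y+w)\,dw=\infty$ almost everywhere, for every positive $h\in L^1(m)$.
\item There is no non-zero $W$-invariant function in $L^1(m)$.
\item For every $u\in\cU$ there is an automorphism of type $u$ which is conservative on $\cA$.
\end{enumerate}
\end{theorem*}

\begin{proof}[Deduction of Theorem \ref{Core}]
Suppose that Theorem \ref{Core} fails. After removing the finite part of the $V$-action we may assume that this part is null. Let $\tilde X=X\times\bR$ be the Maharam extension. The countable group generated by $V$ and the $T_u$ acts on $\tilde X$ preserving a $\sigma$-finite measure, and it commutes with translation in the second coordinate. The $V$-action on $\tilde X$ is conservative by Maharam's theorem for $\bZ^d$ \cite[Theorem 2.1]{RS}.

Let $Y$ be the quotient of $\tilde X\times W$ by the action $v(x,w)=(vx,w-v)$, with the measure $m$ induced by the product measure. The group $W$ acts on the second coordinate, and $[x,w]\mapsto[T_ux,uw]$ is an automorphism of type $u$. Conservativity of $V$ gives (H1). A non-zero invariant function in $L^1(m)$ would project to an absolutely continuous finite $V$-invariant measure on $X$, so (H2) holds. The translations of the coordinate $\bR$ induce automorphisms of type $1$. Hence every set in $\cA$ comes from a $V$-invariant subset of $X$, and (b) gives (H3).
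\end{proof}
\end{no}

\noindent From here until the end of Section \ref{SecFisher} we assume (H1)--(H3) and work towards a contradiction.

\subsection{Invariant functions and projective measures}

\begin{no}\label{Pi}
Fix a Borel function $f>0$ with $\int f\,dm=1$, and let $\zeta$ be the restriction of $fm$ to $\cI$. Convergence in measure refers to $fm$. Define a contraction $\Pi\colon L^1(m)\to L^1(\cI,\zeta)$ by
\[
\int\theta\,\Pi h\,d\zeta=\int\theta h\,dm\qquad(\theta\in L^\infty(\cI)).
\]
We call $h>0$ a \emph{normalized density} if $\Pi h=1$. For example, $f$ is one.

For a function $a$ on $W$ put $(a*h)(y)=\int a(w)h(y-w)\,dw$. Let $\varphi_A$ be the centered Gaussian density on $W$ with positive definite covariance $A$, and write $h_A=\varphi_A*h$. Convolution commutes with multiplication by $\cI$-measurable functions, and $\Pi h_A=\Pi h$.

For $T$ of type $g$, let $T_*h$ be the density of $T_*(hm)$. It equals $h\circ T^{-1}$ times the $\cI$-measurable function $dT_*m/dm$. With $q_T:=\Pi T_*f=dT_*\zeta/d\zeta$ we have
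\begin{equation}\label{Transport}
\Pi T_*h=q_T\cdot(\Pi h)\circ T^{-1},\qquad T_*(h_A)=(T_*h)_{gAg^\top}.
\end{equation}

\begin{lemma*}
The kernel of $\Pi$ is the closed linear span of the functions $c-c(\cdot+w)$ with $c\in L^1(m)$ and $w\in W$. If $\Pi h=0$, then $\|h_{r^2A}\|_1\to0$ as $r\to\infty$, for every $A$.
\end{lemma*}
\begin{proof}
The annihilator of these functions is $L^\infty(\cI)$, so the first claim follows from the Hahn--Banach theorem. The second follows because $\|\varphi_{r^2A}-\varphi_{r^2A}(\cdot+w)\|_1\to0$.
\end{proof}
\end{no}

\begin{no}\label{NoProj}
The next lemma will be applied twice, once to $W$ and once to its dual.

\begin{lemma*}
Let $\beta\colon C(\bP(W))\to L^\infty(Y)$ be linear and positive. Suppose that $\beta(\psi)\circ T=\beta(\psi\circ g)$ for all $\psi$, all $g$ and all $T$ of type $g$. Then $\beta=0$. The same holds with $\psi\circ(g^\top)^{-1}$ in place of $\psi\circ g$.
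\end{lemma*}
\begin{proof}
Taking $g=1$ shows that $\beta$ has values in $L^\infty(\cA)$. So it is given by an $\cA$-measurable family of finite measures $\beta_y$ on $\bP(W)$, with $\beta_{Ty}=g_*\beta_y$. Let $T$ be as in (H3). Then $\beta_{T^ny}=u^n_*\beta_y$ converges to a measure supported on $[e_u]$. By recurrence $\beta_y$ itself is supported on $[e_u]$, for almost every $y$. Two different choices of $[e_u]$ give $\beta_y=0$. The second case is identical, since $(u^\top)^{-1}\in\cU$.
\end{proof}
\end{no}

\subsection{Orbits do not cluster}

\begin{no}\label{Ratio}
Put $K_r(w)=e^{-|w|/r}$. We regard $\psi\in C(\bP(W))$ as a function on $W\setminus\{0\}$. For $L\ge1$ and positive $h\in L^1(m)$ define
\[
R_{r,L}(\psi,h)=\frac{(\psi K_r)*h}{K_{Lr}*h},\qquad\text{so that}\qquad|R_{r,L}(\psi,h)|\le\|\psi\|_\infty .
\]

\begin{lemma*}
$R_{r,L}(\psi,h)-R_{r,L}(\psi,f)\to0$ in measure as $r\to\infty$. The same holds if $|\cdot|$ is replaced by any other Euclidean norm.
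\end{lemma*}
\begin{proof}
Assume $\|\psi\|_\infty\le1$. Put $D_r=K_{Lr}*f$, and let $k_r$ stand for either $\psi K_r$ or $K_{Lr}$. We claim that
\begin{equation}\label{RatioClaim}
(k_r*h')/D_r\to0\text{ in measure whenever }\Pi h'=0 .
\end{equation}
This implies the lemma. Indeed, write $h=\theta f+h'$ with $\theta=\Pi h>0$. Then $(k_r*h)/D_r=\theta\,(k_r*f)/D_r+o(1)$ for both choices of $k_r$, and we take the quotient.

We first prove a uniform bound. Partition $W$ into cubes $Q$ of diameter $Lr$. For $w\in Q$ we have $D_r(y+w)\ge e^{-1}\int_Qf(y+w')\,dw'$. Hence
\[
K_{Lr}*(f/D_r)\le e\sum_Q\sup_QK_{Lr}=:C,
\]
and $C$ does not depend on $r$. Since $K_{Lr}$ is even and $|k_r|\le K_{Lr}$,
\[
\int\frac{|k_r*h'|}{D_r}\,f\,dm\le\int|h'|\cdot\bigl(K_{Lr}*(f/D_r)\bigr)\,dm\le C\|h'\|_1 .
\]
By Lemma \ref{Pi} it therefore suffices to prove \eqref{RatioClaim} for $h'=c-c(\cdot+w)$, where $|c|\le Mf$ for some $M$. In this case $k_r*h'=(k_r-k_r(\cdot+w))*c$. Given $\eps>0$, there is $R$ such that $|k_r(v)-k_r(v+w)|\le\eps K_{Lr}(v)$ whenever $|v|\ge R$ and $r\ge R$. So
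\[
\frac{|k_r*h'|(y)}{D_r(y)}\le\eps M+\frac{2M}{D_r(y)}\int_{|v|\le R}f(y-v)\,dv .
\]
The integral is finite almost everywhere, and $D_r(y)\to\infty$ by (H1).
\end{proof}
\end{no}

\begin{no}\label{NoCluster}
The following statement says that, at most scales, a ball along an orbit carries only a small part of the mass of a much larger ball.

\begin{proposition*}
We have $\displaystyle\lim_{L\to\infty}\Lim_r\int\frac{K_r*f}{K_{Lr}*f}\,f\,dm=0$.
\end{proposition*}
\begin{proof}
For $\psi\ge0$ the function $\Lim_rR_{r,L}(\psi,h)$ decreases with $L$. Its limit as $L\to\infty$ defines a positive linear map $\beta\colon C(\bP(W))\to L^\infty(Y)$. By Lemma \ref{Ratio} this map does not depend on $h$.

It does not depend on the norm either. Let $|\cdot|'$ be a Euclidean norm with $C^{-1}|\cdot|\le|\cdot|'\le C|\cdot|$, and mark the associated objects by a prime. Then $K_{r/C}\le K'_r\le K_{Cr}$, so $R'_{r,L}\ge R_{r/C,\,C^2L}$ for $\psi\ge0$. Since $\Lim$ is invariant under dilations, $\beta'\ge\beta$. By symmetry $\beta'=\beta$.

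Let $T$ have type $g$, and take $|w|'=|gw|$. A change of variables gives
\[
R_{r,L}(\psi,T_*f)\circ T=R'_{r,L}(\psi\circ g,f).
\]
Thus $\beta(\psi)\circ T=\beta(\psi\circ g)$, and $\beta=0$ by Lemma \ref{NoProj}. The limit in the statement is $\int\beta(1)f\,dm$.
\end{proof}
\end{no}

\section{Fisher information at large scales}\label{SecFisher}

\subsection{The limiting Fisher information}

\begin{no}\label{Fisher}
Let $h$ be a normalized density. The set where $K_1*h<\infty$ is invariant and conull. On this set every $h_A$ is positive and smooth along orbits. We write $\partial_v$ for the derivative along orbits in the direction $v\in W$, and $\nabla$ for the corresponding gradient. Define
\[
J(A,h)[v]=\Pi\Bigl(\frac{(\partial_vh_A)^2}{h_A}\Bigr).
\]
This is a quadratic form in $v$ with $\cI$-measurable coefficients.

Let $x$ have law $hm$, let $\xi$ be an independent centered Gaussian vector with covariance $A$, and put $y=x+\xi$. The pair $(y,\xi)$ has density $\varphi_A(\xi)h(y-\xi)$. Differentiating under the integral gives
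\begin{equation}\label{Score}
s_A(y):=\nabla\log h_A(y)=\bE[-A^{-1}\xi\mid y],\qquad J(A,h)[v]=\bE[\langle s_A(y),v\rangle^2\mid\cI].
\end{equation}
Invariant functions have the same value at $x$ and $y$, so $\xi$ is independent of $\cI$. Jensen's inequality gives $J(A,h)[v]\le\langle A^{-1}v,v\rangle$.

Let $A'\ge A$, and let $y'$ be obtained from $y$ by adding an independent centered Gaussian vector with covariance $A'-A$. The same computation gives $s_{A'}(y')=\bE[s_A(y)\mid y']$. Hence
\begin{equation}\label{Pythagoras}
J(A,h)[v]-J(A',h)[v]=\bE\bigl[\langle s_A(y)-s_{A'}(y'),v\rangle^2\bigm|\cI\bigr]\ge0 .
\end{equation}
We can now define the \emph{limiting Fisher information}
\[
\cJ(A)[v]=\Lim_r\,r^2J(r^2A,f)[v]\ \in L^\infty(\cI).
\]

\begin{lemma*}
\begin{enumerate}[\rm(i)]
\item $\cJ(cA)=c^{-1}\cJ(A)$ for $c>0$, and $\cJ(A')\le\cJ(A)$ for $A'\ge A$.
\item $\cJ$ does not change if $f$ is replaced by another normalized density.
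\item If $T$ has type $g$, then $\cJ(gAg^\top)[gv]=\cJ(A)[v]\circ T^{-1}$. In particular $\cJ(A)$ is $\cA$-measurable.
\end{enumerate}
\end{lemma*}
\begin{proof}
Part (i) follows from dilation invariance of $\Lim$ and from \eqref{Pythagoras}.

For (ii) we first show that $J$ is uniformly continuous in $h$. Normalize $v$ by $\langle A^{-1}v,v\rangle=1$. For $a\in\bR$, $b>0$ and $M>0$ put
\[
\Phi_M(a,b)=\sup_{|t|\le M}(2ta-t^2b)=\frac{a^2}{b}-b\,\bigl(|a/b|-M\bigr)_+^2 .
\]
By \eqref{Score} and Jensen's inequality, the $L^1$-distance between $(\partial_vh_A)^2/h_A$ and $\Phi_M(\partial_vh_A,h_A)$ is at most $\eps_M:=\bE(|Z|-M)_+^2$, where $Z$ is a standard normal variable. Moreover
\[
|\Phi_M(a,b)-\Phi_M(a',b')|\le2M|a-a'|+M^2|b-b'|,
\]
and $\|\partial_v\varphi_A\|_1\le1$. So for normalized densities $h,h'$ and arbitrary $A$ and $v$,
\[
\|J(A,h)[v]-J(A,h')[v]\|_{L^1(\zeta)}\le\langle A^{-1}v,v\rangle\bigl(2\eps_M+(2M+M^2)\|h-h'\|_1\bigr).
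\]
Now $J(r^2A,h)=J(r^2A/2,h_{r^2A/2})$, and $\|h_{r^2A/2}-f_{r^2A/2}\|_1\to0$ by Lemma \ref{Pi}. Letting $r\to\infty$ and then $M\to\infty$ proves (ii).

For (iii), note that $h=T_*f/q_T$ is a normalized density and that $\partial_{gv}T_*=T_*\partial_v$. By \eqref{Transport} we get $J(gAg^\top,h)[gv]=J(A,f)[v]\circ T^{-1}$. Now apply (ii).
\end{proof}
\end{no}

\begin{no}\label{Recurrence}
In general, smoothing in one direction can destroy information about the other directions. Recurrence shows that this does not happen in the limit. We write $I$ for the identity operator on $W$.

\begin{proposition*}
Let $u\in\cU$ and $e=e_u$, and let $b$ be a unit vector orthogonal to $e$. Then $\cJ(I+bb^\top)[e]=\cJ(I)[e]$.
\end{proposition*}
\begin{proof}
Put $e'=e_{u^\top}$. We claim that
\begin{equation}\label{Shear}
\cJ(A)[e']\ge\cJ(I)[e]\qquad\text{whenever }\langle Ae',e'\rangle=1 .
\end{equation}
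Let $T$ be of type $u$ and conservative on $\cA$, and put $c_n=\|u^n\|$. By \eqref{RankOne} we have $c_n^{-2}u^nA(u^n)^\top\to ee^\top\le I$. So, given $\eps>0$, we have $u^nA(u^n)^\top\le(1+\eps)c_n^2I$ for large $n$. Lemma \ref{Fisher} yields
\[
\cJ(A)[e']\circ T^{-n}=\cJ\bigl(u^nA(u^n)^\top\bigr)[u^ne']\ge\frac{\cJ(I)[c_n^{-1}u^ne']}{1+\eps}\longrightarrow\frac{\cJ(I)[e]}{1+\eps}.
\]
By recurrence, the left hand side converges to $\cJ(A)[e']$ along a subsequence at almost every point. This proves \eqref{Shear}.

Apply \eqref{Shear} to $u^\top$ with $A=I+bb^\top$, then to $u$ with $A=I$, and then use monotonicity:
\[
\cJ(I+bb^\top)[e]\ge\cJ(I)[e']\ge\cJ(I)[e]\ge\cJ(I+bb^\top)[e].\qedhere
\]
\end{proof}
\end{no}

\subsection{Vanishing of the limiting Fisher information}

\begin{no}\label{Rescaled}
We now work at a scale $r$. Put $F=f_{r^2I}$. Let $x$ have law $fm$, let $\xi$ be an independent standard Gaussian vector, and put $y=x+r\xi$. Thus $y$ has law $Fm$. We write $\bE_r$ for the expectation. In this subsection derivatives along orbits are rescaled, so that $\partial_bG(y)=\frac{d}{dt}\big|_{t=0}G(y+rtb)$. Define
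\[
\ell_y(w)=\log\frac{F(y+rw)}{F(y)}=-\frac{|w|^2}{2}+\log\bE_r[e^{-\langle w,\xi\rangle}\mid y],
\]
and let $s=\nabla\ell_y(0)$ and $\rho=-D^2\ell_y(0)$. We write $s_b=\langle s,b\rangle$.

Every derivative of $\ell_y$ at $0$ is a polynomial in the conditional moments of $\xi$. So all its moments are bounded independently of $r$. We also have $\bE_re^{\ell_y(w)}=1$ and $\bE_re^{2\ell_y(w)}\le e^{|w|^2}$. Since $m$ is invariant, every $G\ge0$ satisfies
\begin{equation}\label{Shift}
\bE_r\,G(y+rw)=\bE_r\bigl[G(y)e^{\ell_y(-w)}\bigr]\le e^{|w|^2/2}\,(\bE_rG^2)^{1/2}.
\end{equation}
If $G$ is a polynomial in the derivatives of $\ell_y$ at $0$, then $GF$ and $\partial_b(GF)$ are integrable. Invariance of $m$ gives $\int\partial_b(GF)\,dm=0$, that is,
\begin{equation}\label{Parts}
\bE_r[\partial_bG+Gs_b]=0 .
\end{equation}
Taking $G=s_b$ and summing over an orthonormal basis gives $\bE_r\tr\rho=\bE_r|s|^2$.

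\begin{lemma*}
Let $\rho^\circ$ be the trace-free part of $\rho$. Then $\Lim_r\bE_r|\rho^\circ|^2=0$.
\end{lemma*}
\begin{proof}
Let $e$ and $b$ be as in Proposition \ref{Recurrence}. Let $\eta$ be an independent standard normal variable, and put $y'=y+r\eta b$ and $\Delta=s_e(y)-\bE_r[s_e(y)\mid y']$. By \eqref{Pythagoras} and Proposition \ref{Recurrence},
\[
\Lim_r\bE_r\Delta^2=\int\bigl(\cJ(I)[e]-\cJ(I+bb^\top)[e]\bigr)\,d\zeta=0 .
\]
Put $G=\langle\rho e,b\rangle=-\partial_bs_e$ and
\[
\Xi=\partial_bG(y)+G(y)\bigl(s_b(y)+\eta\bigr).
\]
The second moment of $\Xi$ is bounded independently of $r$. The pair $(y',\eta)$ has density $F(y'-r\eta b)\varphi(\eta)$, where $\varphi$ is the standard normal density. The product of $\Xi$ with this density is
\[
-\frac{d}{d\eta}\bigl[(GF)(y'-r\eta b)\,\varphi(\eta)\bigr].
\]
Integrating over $\eta$ shows that $\bE_r[\Xi\mid y']=0$. On the other hand, $\eta$ is centered and independent of $y$, so \eqref{Parts} applied to $Gs_e$ gives
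\[
\bE_r[\Xi\,s_e(y)]=\bE_r[(\partial_bG+Gs_b)s_e]=-\bE_r[G\,\partial_bs_e]=\bE_rG^2 .
\]
Hence $\bE_rG^2=\bE_r[\Xi\Delta]\le C(\bE_r\Delta^2)^{1/2}$, and so $\Lim_r\bE_r\langle\rho e,b\rangle^2=0$.

By \S\ref{LinAlg}, finitely many of the linear forms $\rho\mapsto\langle\rho e,b\rangle$ have only the scalars as their common kernel in the space of symmetric operators. So $|\rho^\circ|^2$ is bounded by a constant times the sum of their squares.
\end{proof}
\end{no}

\begin{no}\label{Vanishing}
We now combine this with the absence of clusters.

\begin{proposition*}
We have $\Lim_r\bE_r|s|^2=0$.
\end{proposition*}
\begin{proof}
Let $\Theta_r$ be the law of $\ell_y$ in the Fr\'echet space $C^2(W)$. For $j\ge1$ we have $D^j\ell_y(w)=D^j\ell_{y+rw}(0)$. By \eqref{Shift} and $\ell_y(0)=0$, the expected Sobolev norm of $\ell_y$ in $W^{j,1}$ of any fixed ball is bounded independently of $r$. By the compact Sobolev embedding, the family $(\Theta_r)$ is tight. So there is a probability measure $\Theta$ on $C^2(W)$ with
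\[
\int\Phi\,d\Theta=\Lim_r\int\Phi\,d\Theta_r
\]
for all bounded continuous $\Phi$.

By Lemma \ref{Rescaled} and \eqref{Shift}, for each fixed $w$ the Hessian $D^2\ell(w)$ is $\Theta$-almost surely scalar. By continuity, almost surely this holds for all $w$ at once. A function on $\bR^d$ with scalar Hessian is a sum of functions $\ell_i(w_i)$ with $\ell_i''(w_i)=\ell_j''(w_j)$ for $i\ne j$. As $d\ge2$, these second derivatives are constant. So $\Theta$-almost surely
\[
\ell(w)=\langle a,w\rangle-\tfrac\lambda2|w|^2
\]
for some $a\in W$ and $\lambda\in\bR$. The moment bounds give uniform integrability of $\tr\rho$, so
\[
d\int\lambda\,d\Theta=\Lim_r\bE_r\tr\rho=\Lim_r\bE_r|s|^2 .
\]

Suppose that this number is positive. Then $\lambda>0$ with positive probability, and $e^\ell$ is integrable on this event. Choose $M$ and $p>0$ with $\Theta(\int e^\ell<M)>3p$. Choose $M'$ such that $|\xi|>M'$ has probability at most $p$.

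Let $L\ge1$, and choose $R$ with $\int_{|w|>R}K_L\le p$. The set of $\ell$ with $\int_{|w|\le R}e^\ell<M$ is open, so its $\Theta_r$-measure has $\Lim_r$ at least $3p$. Since $\bE_re^{\ell_y(w)}=1$, the integral $\int_{|w|>R}K_Le^{\ell_y}$ exceeds $1$ with probability at most $p$. Therefore the probability of the event
\begin{equation}\label{Event}
|\xi|\le M'\qquad\text{and}\qquad\int K_L(w)e^{\ell_y(w)}\,dw\le M+1
\end{equation}
has $\Lim_r$ at least $p$.

There is $c>0$, depending only on $d$, such that $K_r\ge c\,r^d\varphi_{r^2I}$ and $K_{Lr}*\varphi_{r^2I}\ge cK_{Lr}$. Translation by $r\xi$ changes $K_r$ and $K_{Lr}$ by a factor of at most $e^{|\xi|}$. Hence
\begin{align*}
(K_r*f)(x)&\ge c\,e^{-|\xi|}r^dF(y),\\
(K_{Lr}*f)(x)&\le c^{-1}e^{|\xi|}(K_{Lr}*F)(y)=c^{-1}e^{|\xi|}r^dF(y)\int K_L(w)e^{\ell_y(w)}\,dw .
\end{align*}
On the event \eqref{Event}, the quotient of the left hand sides is at least $c^2e^{-2M'}/(M+1)$. Neither this bound nor $p$ depends on $L$. This contradicts Proposition \ref{NoCluster}.
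\end{proof}
\end{no}

\subsection{Spectral measures}

\begin{no}
\begin{proof}[Proof of Theorem \ref{Continuous}]
We return to unscaled derivatives. By Proposition \ref{Vanishing} there are $r_n\to\infty$ and positive numbers $\eps_n\to0$ such that $F_n:=f_{r_n^2I}$ satisfies $r_n^2\int|\nabla F_n|^2/F_n\,dm\le\eps_n^2$. By the Cauchy--Schwarz inequality,
\[
\|F_n(\cdot+w)-F_n\|_1\le\eps_n|w|/r_n .
\]
Put $t_n=r_n/\sqrt{\eps_n}$ and fix $A$. For large $n$ the function $f_{t_n^2A}$ is an average of translates of $F_n$ by a Gaussian vector with covariance $t_n^2A-r_n^2I$. Hence
\begin{equation}\label{AllShapes}
\|f_{t_n^2A}-F_n\|_1\le\sqrt{\eps_n\tr A}\longrightarrow0 .
\end{equation}

Let $T$ have type $g$, and put $A=gg^\top$. Writing $\approx$ for a difference which tends to $0$ in $L^1(m)$, we obtain
\begin{equation}\label{AlmostEquiv}
T_*F_n\approx T_*(f_{t_n^2I})=(T_*f)_{t_n^2A}\approx q_T\,f_{t_n^2A}\approx q_TF_n .
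\end{equation}
The first step is \eqref{AllShapes}. The middle approximation is Lemma \ref{Pi}, since $\Pi(T_*f-q_Tf)=0$. The last step follows from \eqref{AllShapes} by dominated convergence, since $\Pi|f_{t_n^2A}-F_n|\le2$ and $q_T\in L^1(\zeta)$.

Let $U_T$ be the Koopman operator of $T$ on $L^2(m)$, and put $a_n=\sqrt{F_n}$. By \eqref{AlmostEquiv},
\begin{equation}\label{AlmostEquiv2}
\|U_Ta_n-\sqrt{q_T}\,a_n\|_2\longrightarrow0 .
\end{equation}
Identify $W$ with its dual, and consider the projection valued measure on $W$ of the unitary representation of $W$ on $L^2(m)$. By (H2) it vanishes on $\{0\}$. So every $\psi\in C(\bP(W))$ defines an operator $\Psi(\psi)$, and $\Psi(1)$ is the identity. These operators commute with multiplication by $L^\infty(\cI)$, and
\[
U_T^{-1}\Psi(\psi)U_T=\Psi(\psi^g),\qquad\text{where }\psi^g:=\psi\circ(g^\top)^{-1}.
\]
Since $\Pi(a_n^2)=1$, the formula
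\[
\int\theta\,\beta_n(\psi)\,d\zeta=\langle\theta\,\Psi(\psi)a_n,a_n\rangle\qquad(\theta\in L^\infty(\cI))
\]
defines positive linear maps $\beta_n\colon C(\bP(W))\to L^\infty(\cI)$ with $\beta_n(1)=1$. Let $\beta$ be their pointwise weak-$*$ limit along our ultrafilter.

Suppose that $q_T$ is bounded on the support of $\theta$. By \eqref{AlmostEquiv2},
\begin{align*}
\int(\theta\circ T)\,\beta_n(\psi^g)\,d\zeta&=\langle\theta\,\Psi(\psi)U_Ta_n,U_Ta_n\rangle=\int\theta q_T\,\beta_n(\psi)\,d\zeta+o(1)\\
&=\int(\theta\circ T)\,\bigl(\beta_n(\psi)\circ T\bigr)\,d\zeta+o(1).
\end{align*}
Thus $\beta(\psi)\circ T=\beta(\psi^g)$ for all $T$ of type $g$. Lemma \ref{NoProj} gives $\beta=0$, whereas $\beta(1)=1$. This contradiction proves Theorem \ref{Continuous}, and with it Theorem \ref{Core}.
\end{proof}
\end{no}

\section{From abelian subgroups to lattices}\label{SecLattice}

Throughout this section $\bG$ is an adjoint $\bQ$-simple group with $\rk_\bQ\bG\ge2$, and $\Gamma<\bG(\bZ)\cap\bG(\bR)^\circ$ has finite index. We fix an action of $\Gamma$ on $(X,\mu)$ in which every unipotent element is conservative. Our aim is to show that $\Gamma$ is tame.

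\subsection{Root groups are tame}

\begin{no}\label{Induce}
Let $X'=\bG(\bQ)\times_\Gamma X$ be the induced $\bG(\bQ)$-space. It is a countable disjoint union of the translates $hX$, $h\in\bG(\bQ)$, and we choose a probability measure in the natural class. A subset of $\Gamma$ which is tame on $X'$ is tame on $X$.

Every unipotent $u\in\bG(\bQ)$ is conservative on $X'$. Indeed, for each $h$ there is $j\ge1$ with $h^{-1}u^jh\in\Gamma$. So $u^j$ preserves $hX$ and is conservative there, and a wandering set for $u$ meets $hX$ in a nullset.

Let $\fg$ be the Lie algebra of $\bG$ over $\bQ$. Let $\ft\subset\fg$ be the set of nilpotent elements $N$ for which $\exp(\bZ N)$ is tame on $X'$. Since finite sets and products of tame sets are tame, $\ft$ is invariant under $\Ad\bG(\bQ)$ and under multiplication by rational numbers.

\begin{lemma*}
If $\fu\subset\fg$ is the Lie algebra of a unipotent $\bQ$-subgroup, then $\ft\cap\fu$ is an ideal of $\fu$.
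\end{lemma*}
\begin{proof}
A nilpotent group with generators $x_1,\dots,x_p$ is a finite product of cyclic groups $\langle x_i\rangle$, with repetitions. This follows by induction on the nilpotency class: the last non-trivial term of the lower central series is central, and it is generated by finitely many iterated commutators of the $x_i$, which satisfy $[x_{i_1},\dots,x_{i_c}]^n=[x_{i_1}^n,x_{i_2},\dots,x_{i_c}]$.

So if $N_1,N_2\in\ft\cap\fu$, then the group generated by $\exp N_1$ and $\exp N_2$ is tame. By Mal'cev's theorem it contains a positive power of $\exp(N_1+N_2)$. Thus $\ft\cap\fu$ is a subspace. It is invariant under $\Ad\exp(\fu)$, hence an ideal.
\end{proof}
\end{no}

\begin{no}\label{Roots}
Let $\bS$ be a maximal $\bQ$-split torus. Its root system $\Phi$ is irreducible of rank at least two, and possibly non-reduced. Let $\fg_\alpha\subset\fg$ be the root spaces. Every non-zero $N\in\fg_\alpha$ lies in an $\mathfrak{sl}_2$-triple $(N,\alpha^\vee,N^-)$ with $N^-\in\fg_{-\alpha}$, and this triple integrates to a $\bQ$-homomorphism $\SL_2\to\bG$. The Weyl group has representatives in $\bG(\bQ)$.

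\begin{proposition*}
We have $\fg_\alpha\subset\ft$ for all $\alpha\in\Phi$.
\end{proposition*}
\begin{proof}
We first find one non-zero root vector in $\ft$. Let $\alpha$ be a root of maximal length. There is a root $\alpha'$ which makes an angle of $45^\circ$ or $60^\circ$ with $\alpha$. Indeed, by irreducibility some root makes an angle of $30^\circ$, $45^\circ$ or $60^\circ$ with $\alpha$. The first case occurs only in $G_2$, where the long roots form a system of type $A_2$.

Put $\mathfrak a=\bigoplus_{j\in\bZ}\fg_{\alpha+j\alpha'}$. Its roots lie in an open half-space, so $\mathfrak a$ is contained in the sum $\fu$ of the positive root spaces for some ordering. It is abelian, because $|2\alpha+j\alpha'|\ge2|\alpha|\sin45^\circ>|\alpha|$ for all $j$. It is a module for an $\mathfrak{sl}_2$-triple attached to $\alpha'$, and this module is non-trivial since $\langle\alpha,\alpha'^\vee\rangle\ne0$. So it has a submodule $\mathfrak v\cong\Sym^k(\bQ^2)$ with $k\ge1$.

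We obtain a homomorphism $\SL_2(\bZ)\ltimes\Sym^k(\bZ^2)\to\bG(\bQ)$. It maps the elements of $\Sym^k(\bZ^2)$ and the unipotent elements of $\SL_2(\bZ)$ to unipotent elements. Theorem \ref{Core}, applied to $X'$, gives $\mathfrak v\subset\ft$. The subspace $\ft\cap\fu$ is invariant under $\bS(\bQ)$, so it is the sum of its intersections with the root spaces. Hence $\ft\cap\fg_\delta\ne0$ for some root $\delta$.

Call two roots \emph{adjacent} if they are neither proportional nor orthogonal. We claim that if $\ft\cap\fg_\delta\neq0$ and $\alpha$ is any root adjacent to $\delta$, then $\fg_\alpha\subset\ft$. By Weyl group invariance we may replace $\alpha$ by $-\alpha$, and so assume $\langle\alpha,\delta^\vee\rangle>0$. Let $0\ne N\in\ft\cap\fg_\delta$. In the $\mathfrak{sl}_2$-module $\bigoplus_j\fg_{\alpha+j\delta}$, the space $\fg_\alpha$ is a weight space of positive weight. Hence $\fg_\alpha=[N,\fg_{\alpha-\delta}]$. The roots $\delta$ and $\alpha-\delta$ are linearly independent, so both are positive for some ordering. Lemma \ref{Induce} now proves the claim.

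Since $\Phi$ is irreducible of rank at least two, every root is adjacent to some root, and the adjacency graph is connected. The proposition follows.
\end{proof}
\end{no}

\subsection{Conjugacy classes are tame}

\begin{no}\label{Conj}
Let $\bU^\pm$ be the unipotent radicals of two opposite minimal $\bQ$-parabolic subgroups containing $\bS$. For a commutative $\bQ$-algebra $R$, let $E(R)<\bG(R)$ be the subgroup generated by $\bU^+(R)$ and $\bU^-(R)$.

Petrov and Stavrova \cite[Theorem 1]{PS} consider a reductive group over a commutative ring $R$, with a parabolic subgroup which meets every non-trivial normal semisimple subgroup properly. They assume that, over the localization of $R$ at each maximal ideal, all irreducible components of the relative root system have rank at least two. They prove that the $R$-points of the unipotent radicals of this parabolic and of an opposite one generate a normal subgroup. Since $\bG$ is $\bQ$-simple, $\bS$ projects with finite kernel to each absolutely simple factor. So the theorem applies, and $E(R)$ is normal in $\bG(R)$ for every $\bQ$-algebra $R$.

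\begin{proposition*}
Let $u\in\Gamma\cap\bU^+(\bQ)$. Then $\{\gamma u^n\gamma^{-1}\mid\gamma\in\Gamma,\ n\in\bZ\}$ is tame.
\end{proposition*}
\begin{proof}
Write $u=\exp N$. Let $R$ be the ring of regular functions on $\bG\times\mathbb A^1$ over $\bQ$, and let $g\in\bG(R)$ and $t\in R$ be the two projections. By normality, $g\exp(tN)g^{-1}$ is a finite product of elements of $\bU^\pm(R)$.

For a basis $(N_j)$ of the Lie algebra of $\bU^\pm$ consisting of root vectors ordered by height, the map $(t_j)\mapsto\prod_j\exp(t_jN_j)$ is an isomorphism of $\bQ$-varieties from affine space to $\bU^\pm$. So there are root vectors $N_1,\dots,N_p$ and functions $P_1,\dots,P_p\in R$ with
\[
g\exp(tN)g^{-1}=\exp(P_1N_1)\cdots\exp(P_pN_p).
\]
The values of the $P_i$ on $\bG(\bZ)\times\bZ$ have a common denominator $D$. Evaluating at $(\gamma,n)$ shows that our set lies in $\exp(\bZ N_1/D)\cdots\exp(\bZ N_p/D)$. This product is tame by Proposition \ref{Roots}.
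\end{proof}
\end{no}

\subsection{The invariant measure}

\begin{no}\label{Final}
Put $G=\bG(\bR)^\circ$. All simple factors of $G$ have real rank at least two, so the lattice $\Gamma$ has Property (T). We use the Nevo--Zimmer theorem \cite{NZ} in the following form, which is due to Boutonnet and Houdayer \cite[Theorem B]{BH}. There is a fully supported probability measure $\sigma$ on $\Gamma$ such that every ergodic $\sigma$-stationary $\Gamma$-space is either measure preserving or has a factor $G/Q$, where $Q$ is a proper parabolic subgroup and $G/Q$ carries the Lebesgue measure class.

A non-trivial unipotent $u\in\Gamma$ is not conservative on such a space $G/Q$. Indeed, $G/Q$ embeds equivariantly in a projective space, where the only recurrent points of a unipotent transformation are its fixed points. The element $u$ is rational, so it has a non-trivial component in every simple factor of $G$. Its fixed points therefore form a proper subvariety of $G/Q$, which is a nullset.

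\begin{proposition*}
The group $\Gamma$ preserves a probability measure equivalent to $\mu$.
\end{proposition*}
\begin{proof}
Otherwise we pass to the complement of the finite part. We may then assume that $\kappa$ has no non-zero invariant vector.

Fix $1\ne u\in\Gamma\cap\bU^+(\bQ)$, and let $M_\eps$ be the constants in \eqref{TameLinear} for the tame set of Proposition \ref{Conj}. Since $h\circ u^n\circ\gamma=(h\circ\gamma)\circ(\gamma^{-1}u^n\gamma)$, the inequality
\begin{equation}\label{Uniform}
\nu(h\circ u^n)\le M_\eps\,\nu(h)+\eps\qquad(n\in\bZ,\ 0\le h\le1,\ \eps>0)
\end{equation}
holds for $\nu=\gamma_*\mu$, for every $\gamma\in\Gamma$. It is preserved under convex combinations and under weak-$*$ limits of states on $L^\infty(X)$. So it holds for a weak-$*$ cluster point $\nu$ of the averages $\frac1N\sum_{j=1}^N\sigma^{*j}*\mu$. This state $\nu$ is $\sigma$-stationary.

Let $C(\Omega)\subset L^\infty(X)$ be a separable unital $\Gamma$-invariant $C^*$-subalgebra. Then $\nu$ defines a stationary, hence non-singular, probability measure on the compact metrizable space $\Omega$. By approximation, \eqref{Uniform} holds for Borel functions on $\Omega$. Thus $\langle u\rangle$ is tame on $(\Omega,\nu)$, and $u$ is conservative there by Lemma \ref{Tame}.

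The $\Gamma$-ergodic components of $\nu$ have the same Radon--Nikodym cocycle as $\nu$ \cite{GS}. So almost all of them are stationary and conservative for $u$. Such a component has no factor $G/Q$, and is therefore invariant. Hence $\nu$ is invariant on $C(\Omega)$. As the subalgebra was arbitrary, $\nu$ is an invariant state on $L^\infty(X)$.

By Day's convexity argument there are almost invariant probability densities in $L^1(X)$. Their square roots are almost invariant unit vectors for $\kappa$. Property (T) now gives a non-zero invariant vector, which is a contradiction.
\end{proof}
\end{no}

\section{Proofs of the theorems from the introduction}\label{SecCollect}

\begin{proof}[Proof of Theorem \ref{Main}]
The implication (i)$\Rightarrow$(ii) is Poincar\'e recurrence, and (ii)$\Rightarrow$(iii) is trivial. Assume (iii). Let $Z$ be the finite kernel of $\Ad|_\Lambda$, and put $\Gamma=\Ad(\Lambda)\cap\bG(\bZ)$. The unipotent elements of $\Gamma$ are conservative on $X/Z$. By Proposition \ref{Final}, $\Gamma$ preserves a probability measure in the class of the image of $\mu$. Its $Z$-invariant lift to $X$ is equivalent to $\mu$, and it is invariant under a subgroup of finite index in $\Lambda$. Averaging over the cosets gives (i).
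\end{proof}

\begin{proof}[Proof of Theorem \ref{SLn}]
Suppose that $e_{12}$ is conservative. The copy of $\SL_2(\bZ)$ in the upper left corner acts on $V=\langle e_{13},e_{23}\rangle\cong\bZ^2$ by the standard representation. Its non-trivial unipotent elements are conjugate to powers of $e_{12}$, and every $e_{ij}$ is conjugate to $e_{12}$. So Theorem \ref{Core} applies, and $V$ is tame. Hence every $\langle e_{ij}\rangle$ is tame. By Carter and Keller \cite{CK}, $\SL_n(\bZ)$ is a finite product of such cyclic groups. So it is tame, and Lemma \ref{Tame} gives the invariant measure. The converse is Poincar\'e recurrence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Sarith}]
Central isogenies preserve $S$-arithmetic groups up to commensurability. So we may assume that $\bG$ is simply connected and that $\Lambda$ has finite index in $\bG(\cO_S)$. As before, we may assume that $\kappa$ has no non-zero invariant vector, and we seek a contradiction. By Theorem \ref{Main} we may also assume that $\Gamma=\Lambda\cap\bG(\cO)$ preserves $\mu$.

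Let $S_f$ be the set of finite places in $S$, and put $H=\prod_{v\in S_f}\bG(K_v)$. The group $H$ has no proper closed subgroup of finite index, so $\Lambda$ is dense in $H$ by strong approximation \cite[Chapter 7]{PR}. The group $\Gamma$ is the intersection of $\Lambda$ with a compact open subgroup of $H$, and it fixes the vector $1$. Hence the representation of $\Lambda$ on the closed span of $\kappa(\Lambda)1$ extends to a continuous representation of $H$. This representation has no non-zero invariant vector. It is therefore a direct sum of subrepresentations $\pi_v$, $v\in S_f$, where $\pi_v$ has no non-zero $\bG(K_v)$-invariant vector.

Choose an $S$-unit whose absolute value at each $v\in S_f$ differs from $1$. Let $\gamma\in\Lambda$ be a positive power of its image under a non-trivial $K$-cocharacter of $\bG$. We apply Oh's uniform bound \cite{Oh} to the groups $\bG(K_v)$, which have rank at least two. In a unitary representation without invariant vectors, it shows that matrix coefficients of unit vectors fixed by a given compact open subgroup decay exponentially, and uniformly in the vectors, along the powers of an unbounded split element. Applied to each $\pi_v$, this gives
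\[
\sum_{n\ge1}\int\sqrt{\omega_{\gamma^n}}\,d\mu=\sum_{n\ge1}\langle\kappa(\gamma^n)1,1\rangle<\infty .
\]
So $\sum_n\omega_{\gamma^n}<\infty$ almost everywhere, and $\gamma$ is not conservative.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Subrel}]
Let $Z$ be the space of pairs $(x,c)$, where $c$ is an $\cS$-class in the orbit of $x$. Equip $Z$ with the integral over $\mu$ of the counting measures. The action $\gamma(x,c)=(\gamma x,c)$ preserves this measure.

The set $E=\{(x,c)\mid x\in c\}$ has measure one, and its translates cover $Z$. By assumption, almost every point of $E$ returns to $E$ under each unipotent $u$. The first return map preserves a finite measure, so $u$ has no wandering subset of $E$ of positive measure. Applying this to the conjugates of $u$ shows that $u$ is conservative on $Z$.

Theorem \ref{Main} provides a positive integrable invariant function $F$ on $Z$. By invariance $F$ depends only on $c$, and $\sum_cF(c)<\infty$ on almost every orbit. The sets $\{x\mid F([x]_\cS)>1/j\}$, $j\ge1$, have the required property.
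\end{proof}

\begin{proof}[Proof of Proposition \ref{NonT}]
Let $\Lambda=\{\gamma_1,\gamma_2,\dots\}$ fail to have Property (T). By Connes and Weiss \cite{CW}, see also \cite[Section 6.3]{BHV}, it has a weakly mixing p.m.p.\ action on a space $(\Omega,P)$ with asymptotically invariant sets of measure $1/2$. After multiplying by a Bernoulli shift we may assume that this action is essentially free.

We choose inductively finite sets $F_1\subset F_2\subset\cdots$ with $\gamma_n\in F_n$, and sets $E_n\subset\Omega$ of measure $1/2$ with
\[
\sum_{\gamma\in F_n}P(\gamma^{-1}E_n\triangle E_n)\le2^{-n}.
\]
Put $h_n=\frac12+1_{E_n}$ and $\mu=\bigotimes_nh_nP$. By Kakutani's theorem the diagonal action on $(\Omega^\bN,\mu)$ is non-singular, with $\omega_\gamma(x)=\prod_jh_j(\gamma x_j)/h_j(x_j)$.

Let $\omega^{(n)}_\gamma$ be the product of the first $n$ factors. It is the cocycle of a measure equivalent to $P^n$. So there is $N_n$ such that, with probability at least $1-2^{-n}$,
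\[
\sum_{i=1}^{N_n}\omega^{(n)}_{\gamma^i}\ge n\qquad\text{for }\gamma=\gamma_1,\dots,\gamma_n .
\]
We require $F_{n+1}$ to contain all these powers $\gamma^i$. Outside a set of measure at most $2^{1-n}$, we then have $\omega_{\gamma^i}=\omega^{(n)}_{\gamma^i}$ for all of them. Hence $\sum_i\omega_{\gamma^i}=\infty$ almost everywhere for every $\gamma$, and the action is e.c.

For each $n$, the function $\gamma\mapsto\langle\kappa(\gamma)1,1\rangle$ is bounded above by the matrix coefficient of $\sqrt{h_1}\otimes\dots\otimes\sqrt{h_n}$ for the ergodic action on $(\Omega^n,P^n)$. The invariant mean of this weakly almost periodic function is $(\int\sqrt{h_1}\,dP)^{2n}$, which tends to $0$. So $1$ is orthogonal to all invariant vectors of $\kappa$, and the finite part is null. Almost every ergodic component of $\mu$ has the required properties.
\end{proof}

\begin{thebibliography}{GHL}

\bibitem[Aa]{Aa} J.~Aaronson, \emph{An introduction to infinite ergodic theory}, Math. Surveys Monogr. 50, Amer. Math. Soc., 1997.

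\bibitem[BHV]{BHV} B.~Bekka, P.~de la Harpe and A.~Valette, \emph{Kazhdan's property (T)}, Cambridge Univ. Press, 2008.

\bibitem[Bl]{Bl} N.~M.~Blachman, The convolution inequality for entropy powers, \emph{IEEE Trans. Inform. Theory} 11 (1965).

\bibitem[BH]{BH} R.~Boutonnet and C.~Houdayer, Stationary characters on lattices of semisimple Lie groups, \emph{Publ. Math. IH\'ES} 133 (2021).

\bibitem[Bu]{Bu} M.~Burger, Kazhdan constants for $\SL(3,\bZ)$, \emph{J. Reine Angew. Math.} 413 (1991).

\bibitem[CK]{CK} D.~Carter and G.~Keller, Bounded elementary generation of $\SL_n(\cO)$, \emph{Amer. J. Math.} 105 (1983).

\bibitem[CW]{CW} A.~Connes and B.~Weiss, Property T and asymptotically invariant sequences, \emph{Israel J. Math.} 37 (1980).

\bibitem[EK]{EK} M.~Einsiedler and A.~Katok, Invariant measures on $G/\Gamma$ for split simple Lie groups $G$, \emph{Comm. Pure Appl. Math.} 56 (2003).

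\bibitem[GHL]{GHL} Y.~Glasner, T.~Hartnick and W.~Lederle, Elementwise conservative actions and new constructions of boomerang subgroups, arXiv:2512.20596.

\bibitem[GL]{GL} Y.~Glasner and W.~Lederle, Strong subgroup recurrence and the Nevo--Stuck--Zimmer theorem, \emph{Proc. Lond. Math. Soc.} (2025); arXiv:2208.14758.

\bibitem[GS]{GS} G.~Greschonig and K.~Schmidt, Ergodic decomposition of quasi-invariant probability measures, \emph{Colloq. Math.} 84/85 (2000).

\bibitem[Ho1]{Ho1} M.~Hochman, A ratio ergodic theorem for multiparameter non-singular actions, \emph{J. Eur. Math. Soc.} 12 (2010).

\bibitem[Ho2]{Ho2} M.~Hochman, Dynamics on fractals and fractal distributions, arXiv:1008.3731.

\bibitem[NZ]{NZ} A.~Nevo and R.~J.~Zimmer, A structure theorem for actions of semisimple Lie groups, \emph{Ann. of Math.} 156 (2002).

\bibitem[Oh]{Oh} H.~Oh, Uniform pointwise bounds for matrix coefficients of unitary representations and applications to Kazhdan constants, \emph{Duke Math. J.} 113 (2002).

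\bibitem[Ol]{Ol} A.~Yu.~Ol'shanskii, On residualing homomorphisms and $G$-subgroups of hyperbolic groups, \emph{Internat. J. Algebra Comput.} 3 (1993).

\bibitem[PS]{PS} V.~Petrov and A.~Stavrova, Elementary subgroups of isotropic reductive groups, \emph{St. Petersburg Math. J.} 20 (2009), 625--644.

\bibitem[PR]{PR} V.~Platonov and A.~Rapinchuk, \emph{Algebraic groups and number theory}, Academic Press, 1994.

\bibitem[RS]{RS} P.~Roy and G.~Samorodnitsky, Maharam extension for nonsingular group actions, arXiv:math/0611891.

\bibitem[Sh]{Sh} Y.~Shalom, Bounded generation and Kazhdan's property (T), \emph{Publ. Math. IH\'ES} 90 (1999).

\bibitem[St]{St} A.~Stepanov, Structure of Chevalley groups over rings via universal localization, \emph{J. Algebra} 450 (2016).

\bibitem[SZ]{SZ} G.~Stuck and R.~J.~Zimmer, Stabilizers for ergodic actions of higher rank semisimple groups, \emph{Ann. of Math.} 139 (1994).

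\bibitem[Ti]{Tits} J.~Tits, Syst\`emes g\'en\'erateurs de groupes de congruence, \emph{C. R. Acad. Sci. Paris S\'er. A} 283 (1976).

\end{thebibliography}
\end{document}
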